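\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\Law{{\mathcal L}}
\newcommand\CP{{\rm CP}}
\newcommand\Id{{\rm Id}}
\newcommand\vol{{\rm vol}}

\title{\bf The exact rate in Kolmogorov's \\ uniform limit theorem for convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $n$-fold convolution of any probability measure on $\R^d$
lies within $C_d\,n^{-2/3}$ of an infinitely divisible law, uniformly over all
convex sets. The exponent is optimal, so Arak's one-dimensional solution of
Kolmogorov's problem extends to every dimension. The smoothness estimate behind
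the proof is a bound on Fisher information. It comes from comparing the minimal
mean-square error estimator with the linear one through Stein's identity.
\end{abstract}

\section{Introduction and main results}\label{sec.1}

Kolmogorov's first uniform limit theorem \cite{K56} states that a sum of $n$
independent, identically distributed real random variables is close in law to an
infinitely divisible one, with an error tending to zero uniformly in the common
distribution. To formulate the question in $\R^d$, write $F^n$ for the $n$-th
convolution power of a probability measure $F$, and set
$$
\rho(F,G) = \sup_K \big|F(K)-G(K)\big|, \qquad
\Delta_d(n) = \sup_F\,\inf_D\,\rho(F^n,D).
$$
Here $K$ runs over the convex Borel sets, $F$ over all probability measures, and
$D$ over the infinitely divisible laws on $\R^d$. For $d=1$, $\rho$ is within a
factor $2$ of the uniform distance between distribution functions.

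It took twenty-five years to find the order of $\Delta_1(n)$. Kolmogorov obtained
the upper bound $Cn^{-1/5}$ and, after work of Prokhorov and Meshalkin, the bound
$Cn^{-1/3}$ \cite{K63}. The final answer,
\begin{equation}\label{eq.arak}
c\,n^{-2/3} \le \Delta_1(n) \le C\,n^{-2/3},
\end{equation}
is due to T.~Arak \cite{A81}. The monograph \cite{AZ88} gives the proof and its
history.

Much less is known for $d\ge2$. Presman \cite{P73} proved the bound $C_d\,n^{-1/3}$
for multivariate distribution functions, that is, for orthants. He used shifted
accompanying compound Poisson laws, for which the exponent $1/3$ cannot be
improved even on the line \cite{IP73}. Zaitsev extended Arak's method of
triangular functions to $\R^d$ and obtained faster rates for symmetric
distributions. G\"otze and Zaitsev carried such estimates over to convex
polyhedra, with constants depending on the number of faces (see \cite{GZ18} and
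its references). To our knowledge, the exponent $2/3$ has not been reached for
general $F$, even for orthants in the plane. For the class of all convex sets, we
know of no earlier proof that $\Delta_d(n)\to0$. Gaussian approximation on convex
sets is by now well understood \cite{B05,L26,Zh26}. It requires moment
assumptions, however, and cannot be uniform in $F$.

Our main result determines the order of $\Delta_d(n)$ in each dimension.

\begin{theorem}\label{thm.main1}
There are a numerical constant $c>0$ and, for every $d\ge1$, a constant $C_d$
such that for all $n\ge1$,
$$
c\,n^{-2/3} \le \Delta_d(n) \le C_d\,n^{-2/3}.
$$
\end{theorem}

The lower bound is Arak's. It follows from \eqref{eq.arak} because half-spaces
are convex and marginals of infinitely divisible laws are infinitely divisible.
Our contribution is the upper bound. Its proof does not use \eqref{eq.arak}. The
constant $C_d$ that it produces is very large, and we make no claim about the
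correct dependence on $d$.

Some restriction on the sets is necessary, since Zaitsev \cite{Z91} showed that
Kolmogorov's theorem fails in total variation. The next result says that it does
hold in total variation at any resolution at which $F^n$ has polynomially large
concentration. Denote by $\|\cdot\|$ the total variation norm, by $B$ the closed
Euclidean unit ball, and by $\gamma_t$ the centered Gaussian measure with
covariance $t\,\Id$. Put $\gamma=\gamma_1$.

\begin{theorem}\label{thm.main2}
Let $A>0$ and let $F$ be a probability measure on $\R^d$ with
$\sup_x F^n(x+B)\ge n^{-A}$. There is an infinitely divisible law $D$ such that
$$
\big\|(F^n-D)*\gamma\big\| \le C(d,A)\,n^{-2/3}.
$$
\end{theorem}

On the integer lattice the smoothing can be removed.

\begin{corollary}\label{cor.lattice}
If $F$ is carried by $\Z^d$ and $\max_x F^n(\{x\})\ge n^{-A}$, then
$\|F^n-D\|\le C(d,A)\,n^{-2/3}$ for some infinitely divisible law $D$.
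\end{corollary}

This covers, for instance, all laws on a box of side polynomial in $n$. The
binomial case is due to Presman \cite{P83}.

\medskip

The analytic tool comes from the work of Ledoux, Nourdin and Peccati \cite{LNP16}
on the deficit in the logarithmic Sobolev inequality. Building on \cite{GSV05},
they express the relative Fisher information of a vector observed in Gaussian
noise as the mean-square gap between the conditional mean and the linear
estimator. By duality, this gap dominates the error in Stein's identity. We use
their argument in the opposite direction. For a sum of independent vectors, the
error in Stein's identity is at most a small multiple of the square root of the
Fisher information at half the noise variance. Iterating shows that a small
amount of noise makes the sum as smooth as a Gaussian vector with the same
covariance. No logarithm is lost in this estimate, which is what allows us to
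reach the exact order.

The other ingredients make this estimate applicable to an arbitrary $F$. They
belong to the inverse Littlewood--Offord theory of Hal\'asz \cite{H77}, Arak
\cite{A81}, and Tao and Vu \cite{TV09}. After a set of mass $n^{-2/3}$ is
removed, $F$ is nearly a linear image of a measure on a lattice of bounded rank.
Gaussian noise can then be inserted in the coordinates of that lattice.

\medskip

Section~\ref{sec.2} gathers the facts we need about $\rho$. The Fisher
information bound is proved in Section~\ref{sec.3}. It is used in
Section~\ref{sec.4} to construct the approximating law on a lattice.
Section~\ref{sec.5} proves Theorem~\ref{thm.main2}, in a slightly stronger form,
and Corollary~\ref{cor.lattice}. Section~\ref{sec.6} deduces
Theorem~\ref{thm.main1}.

Throughout, $Z$ is a standard Gaussian vector independent of all other variables.
The law of $X$ is $\Law(X)$, and $\Law(X;E)=\PP(\{X\in\cdot\}\cap E)$. The
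reflection of a measure $\mu$ is $\check\mu$ and its Fourier transform is
$\widehat\mu$. For a finite positive measure $\Pi$,
$$
\CP(\Pi) = e^{-\|\Pi\|}\sum_{j\ge0}\frac{\Pi^j}{j!}
$$
is the compound Poisson law. The constants $C,c>0$ depend only on $d$ and $A$,
or, in Sections~\ref{sec.3} and~\ref{sec.4}, only on the dimension $r$. We always
assume that $n$ exceeds a threshold depending on the same parameters. Smaller $n$
are covered by enlarging the constants.

\section{Properties of the convex distance}\label{sec.2}

The convex hull of a compact subset of $K$ is compact and contained in $K$. By
inner regularity, it is therefore enough to use compact convex sets in the
definition of $\rho$. For such $K$, the set $K+hB$ is a continuity set of a given
measure for all but countably many $h>0$. Letting $h\to0$ shows that $\rho$ is
jointly lower semicontinuous under weak convergence. This lets us assume that $F$
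has a density.

\begin{lemma}\label{lem.density}
Fix $n$ and $0<\delta\le\frac1{100}$. Suppose that for every absolutely
continuous $F$ there is a shifted compound Poisson law $D$ with
$\rho(F^n,D)\le\delta$. Then $\Delta_d(n)\le7\delta$.
\end{lemma}

\begin{proof}
Let $F$ be arbitrary. For $0<\varepsilon\le1$, let $D_\varepsilon$ be the law
associated with $F*\gamma_\varepsilon$, and let $\Pi_\varepsilon$ be its L\'evy
measure. There is $R>0$, independent of $\varepsilon$, such that
$D_\varepsilon(|x|>R)\le2\delta$.

Suppose that $\lambda H\le\Pi_\varepsilon$, where $0\le\lambda\le1$ and $H$ is a
probability measure on $\{|y|>2R\}$. For some probability measure $D'$,
$$
D_\varepsilon = D'*\CP(\lambda H) \ge e^{-1}\lambda\,(D'+D'*H).
$$
The measure $D'+D'*H$ gives mass at least $1$ to $\{|x|>R\}$. Hence
$\lambda\le6\delta$, and so $\Pi_\varepsilon(|y|>2R)\le6\delta$.

Deleting these jumps gives a law $D'_\varepsilon$ with
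$\rho(D_\varepsilon,D'_\varepsilon)\le6\delta$. In particular
$D'_\varepsilon(|x|>R)\le8\delta$, so that
$|\widehat{D'_\varepsilon}(\theta)|\ge\frac12$ for $|\theta|\le\frac1{2R}$. For
these $\theta$,
$$
\int_{|y|\le2R}\big(1-\cos(\theta\cdot y)\big)\,d\Pi_\varepsilon(y)\le\log2 .
$$
The laws $D'_\varepsilon$ thus have uniformly bounded covariances. Since they
also give mass at least $0.9$ to $RB$, they form a tight family. Any weak limit
point $D$ as $\varepsilon\to0$ is infinitely divisible and satisfies
$\rho(F^n,D)\le7\delta$.
\end{proof}

Write $\partial_hK=\{x:{\rm dist}(x,\partial K)\le h\}$. For any probability
measures $G$ and $D$,
\begin{equation}\label{eq.smoothing}
\rho(G,D) \le \big\|(G-D)*\gamma\big\| + \sup_K G(\partial_{2h}K) + 2\,\PP(|Z|>h),
\end{equation}
where $K$ runs over compact convex sets. Indeed, with $\beta=\PP(|Z|>h)$, we have
$D(K)\le D*\gamma(K+hB)+\beta$ and $G*\gamma(K+hB)\le G(K+2hB)+\beta$. The lower
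bound on $D(K)$ is obtained in the same way from the sets
$\{x:x+hB\subset K\}$.

The next lemma bounds the mass of a boundary layer by the mass of slabs. It is a
metric version of an argument of Fox, Kwan and Spink \cite{FKS23} for sets in
convex position.

\begin{lemma}\label{lem.layer}
Let $h>0$ and let $S_0,\ldots,S_d$ be independent random vectors in $\R^d$.
Assume that $\PP(|e\cdot S_j-a|\le2dh)\le\varepsilon$ for all $j$, all unit
vectors $e$ and all $a\in\R$. Then, for every compact convex set $K$,
$$
\PP(S_0+\cdots+S_d\in\partial_hK)^{2^{d+1}} \le d(d+1)\,\varepsilon .
$$
\end{lemma}

\begin{proof}
Take independent copies $S'_j$, and form the $2^{d+1}$ sums obtained by choosing
$S_j$ or $S'_j$ for each $j$. By $d+1$ applications of the Cauchy--Schwarz
inequality, the left-hand side is at most the probability that all these sums
lie in $\partial_hK$. Put $z_j=S'_j-S_j$. Outside an event of probability at most
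$d(d+1)\varepsilon$, each $z_j$ is at distance more than $2dh$ from the span of
any $d-1$ of the others. We show that in this case the sums cannot all lie in
$\partial_hK$.

Any $d$ of the $z_j$ form a basis, so there is a relation $\sum_jc_jz_j=0$ with
all $c_j\ne0$. After exchanging $S_j$ and $S'_j$ where necessary, all $c_j$ are
positive. The origin is then interior to the simplex with vertices $z_j$.
Consider a facet of this simplex, at distance $b$ from the origin. Its unit
normal is $b\sum z_j^*$, where $(z_j^*)$ is the basis dual to the vertices of
the facet. Since $|z_j^*|<1/(2dh)$, we get $b>2h$. Consequently
$\max_je\cdot z_j>2h$ for every unit vector $e$.

Suppose that $x=\sum_jS_j$ is within $h$ of a point of $\partial K$, and let $e$
be an outer unit normal to $K$ at that point. If $e\cdot z_j>2h$, the sum $x+z_j$
is at distance more than $h$ from $K$.
\end{proof}

\section{Fisher information of a smoothed sum}\label{sec.3}

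Let $W=\sum_iW_i$ be a finite sum of independent centered vectors in $\R^r$ with
$|W_i|\le1$, and let $\Gamma$ be its covariance matrix. For $t>0$, the
observation $T=W+\sqrt t\,Z$ has covariance $V=\Gamma+t\,\Id$. Denote its density
by $p$ and its score by $\sigma=-\nabla\log p$. The standardized Fisher
information of $T$ is
$$
{\rm J} = \E\,\big|V^{1/2}\sigma(T)\big|^2 .
$$
Gaussian integration by parts gives the classical formulas
$$
\E(W\,|\,T)=T-t\,\sigma(T), \qquad
\E\,{\rm Cov}(W\,|\,T)=t\,\Id-t^2\,\E\big(\sigma(T)\otimes\sigma(T)\big).
$$
A conditional covariance is non-negative, so
\begin{equation}\label{eq.crude}
{\rm J}\le r+t^{-1}\,{\rm Tr}\,\Gamma .
\end{equation}

Following \cite{LNP16}, subtract the best linear estimator from the conditional
mean:
$$
U=\E(W\,|\,T)-\Gamma V^{-1}T=t\,\big(V^{-1}T-\sigma(T)\big).
$$
Since $\E(\sigma(T)\otimes T)=\Id$, we have
\begin{equation}\label{eq.gap}
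{\rm J}=r+t^{-2}\,\E\,|V^{1/2}U|^2 .
\end{equation}
Testing $U$ against a smooth compactly supported function $\phi$ produces the
error in Stein's identity:
\begin{equation}\label{eq.stein}
t^{-1}\,\E\big(\phi(T)\,VU\big)=\E\big(W\phi(T)-\Gamma\nabla\phi(T)\big).
\end{equation}

\begin{proposition}\label{prop.fisher}
If ${\rm Tr}\,\Gamma\le n$ and $t\ge n^{1/200}$, then ${\rm J}\le C$.
\end{proposition}

\begin{proof}
Let ${\rm J}^*(t)$ be the supremum of ${\rm J}$ over all sums as above with
${\rm Tr}\,\Gamma\le n$. We prove that
\begin{equation}\label{eq.recursion}
{\rm J}^*(t)\le r+\frac{64r^3}{t}\,{\rm J}^*(t/2), \qquad t\ge8 .
\end{equation}
Applying this $200$ times and then using \eqref{eq.crude} gives
${\rm J}^*(t)\le C+Ct^{-200}(r+n)\le C$, as required.

Let $\E\,\phi(T)^2\le1$ and let $P_i$ be the law of $W_i$. Since $W_i$ is
centered, the right-hand side of \eqref{eq.stein} equals
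\begin{equation}\label{eq.expansion}
\sum_i\int w\int_0^1
\E\big[\partial_w\phi(T-W_i+\lambda w)-\partial_w\phi(T)\big]\,d\lambda\,dP_i(w).
\end{equation}
Fix $i$, $w$ and $\lambda$. With independent standard Gaussian vectors $Z_1,Z_2$,
write
$$
T=T'+W_i+\sqrt{t/2}\,Z_2, \qquad T'=W-W_i+\sqrt{t/2}\,Z_1 .
$$
Let $\sigma'$ and $V'$ be the score and the covariance of $T'$. Note that
$V'\ge\Gamma+(\frac t2-1)\Id\ge\frac14V$. Put
$$
\zeta=\sqrt{2/t}\,(\lambda w-W_i), \qquad M=e^{\zeta\cdot Z_2-|\zeta|^2/2}.
$$
The variable $M$ is independent of $T'$, and $\E(M-1)^2\le e^{8/t}-1\le16/t$.
Translating $Z_2$ and then integrating by parts in $T'$, we find that the
expectation in \eqref{eq.expansion} is
$$
\E\big[\partial_w\phi(T)\,(M-1)\big]
=\E\big[\phi(T)\,(M-1)\;w\cdot\sigma'(T')\big].
$$
By the Cauchy--Schwarz inequality and independence, its absolute value is at most
$$
\frac4{\sqrt t}\,|V'^{-1/2}w|\,{\rm J}^*(t/2)^{1/2}
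\le\frac8{\sqrt t}\,|V^{-1/2}w|\,{\rm J}^*(t/2)^{1/2}.
$$
Multiply \eqref{eq.stein} by $V^{-1/2}$ and use $\sum_i\E|V^{-1/2}W_i|^2\le r$.
This gives
$$
t^{-1}\big|\E\big(\phi(T)\,V^{1/2}U\big)\big|
\le\frac{8r}{\sqrt t}\,{\rm J}^*(t/2)^{1/2}.
$$
As $U$ is a function of $T$, duality shows that each coordinate of
$t^{-1}V^{1/2}U$ has ${\rm L}^2$ norm bounded by the right-hand side. Inserting
this in \eqref{eq.gap} proves \eqref{eq.recursion}.
\end{proof}

We now put the estimate in the form in which it will be used. Let $X$ be a random
vector in $\R^r$ with law $\mu$, mean $b$ and covariance $\Sigma$. Assume that,
for some $R>0$,
\begin{equation}\label{eq.setting}
|X|\le R, \qquad t\ge16R^2\,n^{1/100}.
\end{equation}
Define a Euclidean norm by $|y|_*^2=y\cdot(t\,\Id+n\Sigma)^{-1}y$. Then
\begin{equation}\label{eq.variance}
\E\,|X-b|_*^2\le r/n .
\end{equation}
Let $\mathcal F$ be the class of $C^6$ functions $f$ on $\R^r$ such that
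$$
|\partial_{y_1}\cdots\partial_{y_k}f|\le|y_1|_*\cdots|y_k|_*
$$
everywhere, for $1\le k\le6$ and all $y_1,\ldots,y_k$. Call a probability measure
\emph{spread} if it has one of the measures
\begin{equation}\label{eq.factors}
\mu^{\lfloor n/2\rfloor}, \qquad \CP\big(\tfrac n{16}\,\Law(X-Y)\big)
\end{equation}
as a convolution factor, where $Y$ is independent of $X$ and $|Y|\le R$.

\begin{corollary}\label{cor.smooth}
If $\nu$ is spread and $\chi$ is measurable with $|\chi|\le1$, then
$y\mapsto\int\chi(x+y)\,d(\nu*\gamma_t)(x)$ belongs to $C\mathcal F$.
\end{corollary}

\begin{proof}
By scaling, take $R=\frac14$. The measure $\nu*\gamma_t$ has the factor
$(\nu_0*\gamma_{t/6})^6$, where $\nu_0$ is $\mu^{\lfloor n/12\rfloor}$ or
$\CP(\frac n{96}\Law(X-Y))$. Each derivative may be placed on a different copy of
$\nu_0*\gamma_{t/6}$. It is thus enough to show that the density $p$ of this
measure satisfies $\int|\partial_yp|\le C|y|_*$.

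In the first case, after centering, Proposition~\ref{prop.fisher} gives
$$
\int|\partial_yp|=\E\,|y\cdot\sigma(T)|\le|V^{-1/2}y|\,{\rm J}^{1/2}\le C|y|_* .
$$
In the second case, $\nu_0$ is the limit in total variation, as $m\to\infty$, of
$$
\Big(\big(1-\tfrac n{96m}\big)\delta_0+\tfrac n{96m}\,\Law(X-Y)\Big)^m .
$$
These laws have covariance at least $\frac n{96}\Sigma$, with trace at most $n$.
The same bound therefore holds for them, and it passes to the limit.
\end{proof}

\section{Approximation on a lattice}\label{sec.4}

Keep the assumption \eqref{eq.setting}, and suppose in addition that $X$ takes
its values in a lattice $\Lambda\subset\R^r$. The aim is to approximate $\mu^n$
by an infinitely divisible law carried by the same lattice.

\begin{proposition}\label{prop.lattice}
There exist $a\in\Lambda$, a finite positive measure $\Pi$ on $\Lambda$, and a
vector $Y$, independent of $X$ and with values in the support of $\mu$, such that
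$\Pi\ge\frac n8\Law(X-Y)$ and
\begin{equation}\label{eq.lattice1}
\big\|\big(\mu^n-\delta_a*\CP(\Pi)\big)*\gamma_t\big\|\le C\,n^{-2/3}.
\end{equation}
Moreover,
\begin{equation}\label{eq.lattice2}
\big\|\mu^{\lfloor n/2\rfloor}*(\delta_0-\mu*\check\mu)*\gamma_t\big\|\le C/n .
\end{equation}
\end{proposition}

We first solve the corresponding problem for generators. Let $\mu_0$ be the law
of $\xi=X-b$, and put
$$
L_{a,\Pi}f=\partial_af(0)+\int\big(f(y)-f(0)\big)\,d\Pi(y).
$$

\begin{lemma}\label{lem.generator}
There exist $a\in\Lambda$, a finite positive measure $\Pi$ on $\Lambda$, and $Y$
as in Proposition~\ref{prop.lattice}, such that $\Pi\ge\frac n8\Law(X-Y)$ and
$$
\big|L_{a,\Pi}f-L_{nb,\,n\mu_0}f\big|\le C\,n^{-2/3}
\quad\text{for all } f\in\mathcal F .
$$
\end{lemma}

\begin{proof}
In this proof only, $|\cdot|$ stands for $|\cdot|_*$. Set $u=n^{-1/3}$ and
$v=n^{-1/6}$, so that
$$
u^2=v^4=\frac1{nu}=\frac1{nv^2}=n^{-2/3}.
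$$
By \eqref{eq.variance}, $\E(|\xi|;|\xi|>w)\le r/(nw)$ for every $w>0$, and
$q=\PP(|\xi|\le u)\ge\frac12$. Let $Y,Y_1,\ldots,Y_4$ have the law of $X$ given
$|\xi|\le u$, and be independent of each other and of all other variables. Put
$\eta=Y-b$. Since $\xi$ is centered,
$$
\E|\eta|^2\le\frac{2r}n, \qquad |\E\eta|\le\frac{2r}{nu}.
$$
Take two independent copies of $X$ and label them $X_+$ and $X_-$, so that
$\xi_\pm=X_\pm-b$ satisfy $|\xi_+|\ge|\xi_-|$.

\medskip\noindent\emph{Step 1: jumps in $\Lambda$.} Define
\begin{align*}
\Pi_1={}&nq^2\Big[\tfrac14\,\Law(Y_1-Y_2)+\tfrac1{24}\,\Law(3Y_1-Y_2-Y_3-Y_4)\Big]\\
&+\tfrac n2\,\Law\big(X_+-X_-;\ |\xi_+|>u,\ |\xi_-|\le v\big)\\
&+\tfrac n2\,\Law\big(X_+-Y;\ |\xi_-|>v\big)+\tfrac n2\,\Law\big(X_--Y;\ |\xi_-|>v\big)
\end{align*}
and $a_1=nb-\int y\,d\Pi_1$. We check that $(a_1,\Pi_1)$ satisfies the required
estimate. By the choice of $a_1$, the two generators agree on affine functions.
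Write $f$ as an affine function plus $Q+g$, where $Q$ is the quadratic term of
its Taylor expansion at $0$. The $k$-th derivative of $g$ at $y$ has norm at most
$|y|^{3-k}$ for $k=0,1,2$.

We have $n\,\E Q(\xi)=\frac n2\,\E Q(X_+-X_-)$. The first line of $\Pi_1$
integrates $Q$ to $nq^2\,\E Q(\eta-\E\eta)$, which is exactly the contribution of
the event $\{|\xi_+|\le u\}$. A discrepancy therefore arises only on
$\{|\xi_-|>v\}$, where $|\eta|\le|\xi_-|$. It is at most
$$
Cn\,\E\big(|\xi_+|\,|\xi_-|;\ |\xi_-|>v\big)
=Cn\,\big(\E(|\xi|;|\xi|>v)\big)^2\le\frac C{nv^2}.
$$

Next compare $\int g\,d\Pi_1$ with
$n\,\E g(\xi)=\frac n2\,\E\big(g(\xi_+)+g(\xi_-)\big)$, on three events in turn.

On $\{|\xi_-|>u\}$, the integrands differ by at most $C|\xi_+|^2|\xi_-|$,
whichever of the last two lines of $\Pi_1$ applies. The error is at most
$Cn\,\E|\xi|^2\,\E(|\xi|;|\xi|>u)\le C/(nu)$.

On $\{|\xi_-|\le u<|\xi_+|\}$, the error is
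$$
nq\,\E\big(g(\xi-\eta)-g(\xi)-g(\eta);\ |\xi|>u\big).
$$
The integrand is $-\partial_\eta g(\xi)+O(|\xi|\,|\eta|^2)$. By independence, the
error is at most
$$
n\,\E|\xi|^2\,|\E\eta|+Cn\,\E(|\xi|;|\xi|>u)\,\E|\eta|^2\le\frac C{nu}.
$$

On $\{|\xi_+|\le u\}$, the first line of $\Pi_1$ is to be compared with
$nq^2\,\E g(\eta)$. Replacing $g$ by its cubic Taylor term $g_3$ costs
$Cn\,\E|\eta|^4\le Cu^2$. We have $\E g_3(Y_1-Y_2)=0$ and
$$
\E g_3(3Y_1-Y_2-Y_3-Y_4)=24\,\E g_3(\eta-\E\eta).
$$
The remaining error is thus at most $Cn\,|\E\eta|\,\E|\eta|^2\le C/(nu)$.

\medskip\noindent\emph{Step 2: decomposition of the drift.} On the event
$\{|\xi_-|\le u<|\xi_+|\}$, the vector $X_-$ has the law of $Y$. Using
$nb=\frac n2\,\E(X_++X_-)$, we obtain
$$
a_1=n\,\E Y+z, \qquad z=n\,\E\big(X_--Y;\ u<|\xi_-|\le v\big).
$$
The same event contributes $nq\,\Law(X-Y;|\xi|>u)$ to $\Pi_1$. Hence
$\Pi_2=\frac{nq}2\,\Law(X-Y;\ u<|\xi|\le v)$ satisfies
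\begin{equation}\label{eq.reserve}
\Pi_1-\Pi_2\ge\tfrac{nq}4\,\Law(X-Y)\ge\tfrac n8\,\Law(X-Y).
\end{equation}
The part $\Pi_1-\Pi_2$ will not be modified. For $x\ne b$,
$$
\PP(X_-=x)\le2\mu(\{x\})\,\PP(|\xi|\ge|x-b|)\le\frac{2r\,\mu(\{x\})}{n\,|x-b|^2}.
$$
Also $|\xi|^2\ge\frac u2|X-Y|$ whenever $|\xi|>u$. It follows that
$n\,\Law(X_--Y;\ u<|\xi_-|\le v)$ has a density $\omega$ with respect to $\Pi_2$,
and that
$$
z=\int\omega(y)\,y\,d\Pi_2(y), \qquad 0\le\omega(y)\,|y|\le\frac{16r}{nu}.
$$

By Carath\'eodory's theorem for cones, there is a positive measure
$\sum_j\lambda_j\delta_{y_j}$ with at most $C$ atoms, all in the support of
$\Pi_2$, which gives the same integrals as $\Pi_2$ to $\omega(y)y$ and to all
polynomials of degree at most $5$. Both measures are carried by $\{|y|\le2v\}$,
and both integrate $|y|^2$ to at most $2r$. They therefore integrate $|y|^6$ to at
most $Cv^4$. By Taylor's formula, we may replace $\Pi_2$ by this measure at a cost
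$Cv^4$. Now $z=\sum_jc_jy_j$ with $c_j=\lambda_j\omega(y_j)$.

\medskip\noindent\emph{Step 3: drift in $\Lambda$.} If $\lambda_j<1$, remove
$c_jy_j$ from the drift. This costs at most $16r/(nu)$. If $\lambda_j\ge1$,
replace $c_j$ by $\lceil c_j\rceil$ and add
$$
\big(\lceil c_j\rceil-c_j\big)
\Big(\tfrac13\,\delta_{-y_j}+\tfrac16\,\delta_{2y_j}-\delta_{y_j}\Big)
$$
to $\lambda_j\delta_{y_j}$. The resulting measure is still positive. The generator
is unchanged on polynomials of degree at most $3$, so the cost is
$C|y_j|^4\le Cv^4$. (Matching moments by an integer shift and a few jump sizes
goes back to the work on the binomial law; see \cite{P83}.)

Finally, write $n\,\E Y=nx_0+\sum_jc'_jy'_j$ with at most $r$ terms, where $x_0$ is
a value of $Y$ and the $y'_j$ are differences of values of $Y$. Replace $c'_j$ by
$\lfloor c'_j\rfloor$, and add $(c'_j-\lfloor c'_j\rfloor)\delta_{y'_j}$ to the
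L\'evy measure. This costs $C|y'_j|^2\le Cu^2$.

The drift now belongs to $\Lambda$. A bounded number of changes has been made,
each costing at most $Cn^{-2/3}$. The lower bound on $\Pi$ follows from
\eqref{eq.reserve}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.lattice}]
The vector $X-X'$, with $X'$ an independent copy of $X$, is centered. So
\eqref{eq.lattice2} follows from Corollary~\ref{cor.smooth}, Taylor's formula at
second order, and \eqref{eq.variance}. Using Taylor's formula twice gives in the
same way
$$
\big\|(\mu_0-\delta_0)^2*\nu*\gamma_t\big\|\le C\big(\E|\xi|_*^2\big)^2\le C/n^2
$$
for every spread measure $\nu$. Now
$$
\CP(\mu_0)-\mu_0=(\mu_0-\delta_0)^2*\int_0^1(1-\lambda)\,\CP(\lambda\mu_0)\,d\lambda,
$$
and $\mu_0^j*\CP((n-1-j)\mu_0)$ is spread for $0\le j<n$ (take $Y=b$ in
\eqref{eq.factors}). A telescoping sum then yields
\begin{equation}\label{eq.accompanying}
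\big\|\big(\mu^n-\delta_{nb}*\CP(n\mu_0)\big)*\gamma_t\big\|\le C/n .
\end{equation}

Take $a$ and $\Pi$ from Lemma~\ref{lem.generator}, and for $0\le\lambda\le1$ set
$$
D_\lambda=\delta_{(1-\lambda)nb+\lambda a}*\CP\big((1-\lambda)n\mu_0+\lambda\Pi\big).
$$
Every $D_\lambda$ is spread. Given $|\chi|\le1$, let
$f_\lambda(y)=\int\chi(x+y)\,d(D_\lambda*\gamma_t)(x)$. Then
$$
\frac d{d\lambda}\,f_\lambda(0)=L_{a,\Pi}f_\lambda-L_{nb,\,n\mu_0}f_\lambda .
$$
By Corollary~\ref{cor.smooth} and Lemma~\ref{lem.generator}, this is at most
$Cn^{-2/3}$ in absolute value. Hence $\|(D_1-D_0)*\gamma_t\|\le Cn^{-2/3}$, and
\eqref{eq.lattice1} follows from \eqref{eq.accompanying}.
\end{proof}

\section{Proof of Theorem~\ref{thm.main2}}\label{sec.5}

Let $F$ be a probability measure on $\R^d$. For a Borel set $\Omega$ of positive
mass, let $F_\Omega$ be $F$ conditioned on $\Omega$, and put
$$
\psi_\Omega(\theta)=\bigg(\int_\Omega\int_\Omega
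\big|1-e^{i\theta\cdot(x-x')}\big|^2\,dF(x)\,dF(x')\bigg)^{1/2}.
$$
This function is subadditive in $\theta$ and non-decreasing in $\Omega$. Since
$\psi_\Omega^2=2F(\Omega)^2(1-|\widehat{F_\Omega}|^2)$, we have
\begin{equation}\label{eq.psi}
|\widehat{F_\Omega}|\le1-\tfrac14\,\psi_\Omega^2 .
\end{equation}
Set $s=n^{-9/20}$, so that $ns^2=n^{1/10}$, and
$$
\Theta(\Omega,k)=\big\{\theta\in\R^d:\ \psi_\Omega(\theta)\le ks,\ |\theta|\le kn\big\}.
$$
We prove the following statement.

\begin{theorem}\label{thm.main2bis}
If $\vol\,\Theta(\R^d,1)\ge n^{-A}$, there is a shifted compound Poisson law $D$
such that $\|(F^n-D)*\gamma\|\le C\,n^{-2/3}$.
\end{theorem}

This implies Theorem~\ref{thm.main2}. Indeed, Esseen's inequality \cite{E66}
states that every probability measure $G$ on $\R^d$ satisfies
\begin{equation}\label{eq.esseen}
\sup_xG(x+B)\le C\int_B|\widehat G(\theta)|\,d\theta .
\end{equation}
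By \eqref{eq.psi}, for $G=F^n$ the right-hand side is at most
$C\,\vol\,\Theta(\R^d,1)+Ce^{-ns^2/4}$. The hypothesis of
Theorem~\ref{thm.main2} therefore gives $\vol\,\Theta(\R^d,1)\ge n^{-A-1}$.

Assume from now on the hypothesis of Theorem~\ref{thm.main2bis}. We first find a
set $\Omega$ on which the characters corresponding to large values of
$|\widehat{F_\Omega}|$ are all nearly constant.

\begin{lemma}\label{lem.regular}
There is a Borel set $\Omega$ with $F(\Omega)\ge1-n^{-2/3}$ such that
$|1-e^{i\theta\cdot(x-x')}|\le n^{-1/10}$ for all $\theta\in\Theta(\Omega,1)$ and
$x,x'\in\Omega$.
\end{lemma}

\begin{proof}
Start with $\Omega_1=\R^d$. Given $\Omega_k$ with $F(\Omega_k)\ge\frac12$, put
$\Theta_k=\Theta(\Omega_k,k)$ and
$$
\kappa_k(y)=\bigg(\frac1{\vol\,\Theta_k}\int_{\Theta_k}
|1-e^{i\theta\cdot y}|^2\,d\theta\bigg)^{1/2}.
$$
By Fubini's theorem, there is $x_k$ with
$\int_{\Omega_k}\kappa_k(x-x_k)^2\,dF(x)\le2k^2s^2$. Let
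$$
\Omega_{k+1}=\big\{x\in\Omega_k:\ \kappa_k(x-x_k)\le\tfrac18\,n^{-1/10}\big\}.
$$
This step removes mass at most $128k^2n^{-7/10}$. The construction may thus be
carried out for all $k\le(\log n)^2$, with a total loss of at most $n^{-2/3}$.

The sets $\Theta_k$ increase, and $n^{-A}\le\vol\,\Theta_k\le(2kn)^d$. So
$\vol\,\Theta_{k+1}\le\frac32\vol\,\Theta_k$ for some $k\le(\log n)^2$. Take
$\Omega=\Omega_{k+1}$ and let $\theta\in\Theta(\Omega,1)$. Both $\Theta_k$ and
$\theta+\Theta_k$ lie in $\Theta_{k+1}$, so their intersection has volume at least
$\frac12\vol\,\Theta_k$. Take the quadratic mean, over $\theta'$ in this
intersection, of the inequality
$$
|1-e^{i\theta\cdot y}|\le|1-e^{i\theta'\cdot y}|+|1-e^{i(\theta'-\theta)\cdot y}| .
$$
We obtain $|1-e^{i\theta\cdot y}|\le2\sqrt2\,\kappa_k(y)$. It remains to note that
$\kappa_k(x-x')\le\frac14n^{-1/10}$ for $x,x'\in\Omega$.
\end{proof}

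Translating $F$ if necessary, assume that $0\in\Omega$. Put
$$
\Theta=\Theta(\Omega,1), \qquad [y]=\sup_{\theta\in\Theta}|1-e^{i\theta\cdot y}| .
$$
The function $[\,\cdot\,]$ is even and subadditive. It satisfies $[y]\le n|y|$
everywhere and $[x]\le n^{-1/10}$ on $\Omega$. If $[y]\le1$, then
$\cos(\theta\cdot y)\ge\frac12$ on $\Theta$, so that
$|\widehat{1_\Theta}(y)|\ge\frac12\vol\,\Theta$. By Plancherel's identity,
\begin{equation}\label{eq.bohr}
\vol\{y:[y]\le1\}\le\frac C{\vol\,\Theta}\le C\,n^A .
\end{equation}

The next lemma provides the lattice. Its proof uses the greedy selection of
\cite{TV09}. Let $N=\lfloor n^{1/100}\rfloor$.

\begin{lemma}\label{lem.lift}
There exist an integer $1\le r\le C$, a lattice $\Lambda\subset\R^r$, a linear
map $\Phi:\R^r\to\R^d$ and a Borel map $\ell:\Omega\to\Lambda\cap[-N,N]^r$ such
that
\begin{itemize}
\item[\rm(i)] $|x-\Phi\ell(x)|\le n^{-3}$ for all $x\in\Omega$;
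\item[\rm(ii)] $[\Phi z]\le n^{-1/20}$ for all $z\in\Lambda$ with $|z|\le N^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a sequence $v_1,\ldots,v_r\in\Omega$ free if $|\sum_jk_jv_j|>n^{-3}$ for all
integers $|k_j|\le N$ that are not all zero. There is no free sequence of length
$r_0=\lceil100(A+3d)\rceil+1$. Otherwise, the $(N+1)^{r_0}$ balls of radius
$\frac12n^{-3}$ centered at the points $\sum_jk_jv_j$, $0\le k_j\le N$, would be
disjoint subsets of $\{[y]\le1\}$. This would contradict \eqref{eq.bohr}.

Choose a maximal free sequence and put $\Phi z=\sum_jz_jv_j$. (If the sequence is
empty, take $r=1$ and $v_1=0$.) By maximality, for each $x\in\Omega$ there are
integers $1\le k\le N$ and $|k_j|\le N$ with $|kx-\sum_jk_jv_j|\le n^{-3}$. Take
the first such choice in a fixed enumeration and set
$\ell(x)=(k_1/k,\ldots,k_r/k)$. Then (i) holds, and
$[\Phi\ell(x)]\le2n^{-1/10}$. Let $\Lambda$ be the lattice generated by $\Z^r$ and
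the finite set $\ell(\Omega)$.

For each $k\le N$, the values of $\ell$ with denominator $k$ generate a subgroup
of $(k^{-1}\Z/\Z)^r$. This subgroup has order at most $N^r$, so at most
$r\log_2N$ of these values suffice to generate it. Each of them has order at most
$N$. Hence every $z\in\Lambda$ is congruent modulo $\Z^r$ to a sum $z'$ of at most
$rN^2\log_2N$ values of $\ell$. In particular $|z'|\le CN^4$. For $|z|\le N^4$,
$$
[\Phi z]\le[\Phi z']+Cn^{-1/10}\,|z-z'|\le CN^4n^{-1/10}\le n^{-1/20}. \qedhere
$$
\end{proof}

Let $\mu$ be the image of $F_\Omega$ under $\ell$, and let $F_1=\Phi_*\mu$ be the
image of $\mu$ under $\Phi$. Put $t=\frac12N^4$. Then \eqref{eq.setting} holds
with $R=\sqrt r\,N$. We can now transfer estimates from $\R^r$ to $\R^d$.

\begin{lemma}\label{lem.transfer}
Let $\nu_1,\nu_2$ be probability measures on $\Lambda$. Suppose that each has one
of the factors \eqref{eq.factors}, with $Y$ taking values in the support of $\mu$.
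Then
$$
\big\|\Phi_*(\nu_1-\nu_2)*\gamma\big\|
\le C\,\big\|(\nu_1-\nu_2)*\gamma_t\big\|+C/n .
$$
\end{lemma}

\begin{proof}
Let $P=\{y:[y]\le n^{-1/20}\}$, and let $P_m$ be the sumset $P+\cdots+P$ with $m$
terms. The set $P$ is closed and symmetric, and it contains $n^{-2}B$. We first
show that
\begin{equation}\label{eq.growth}
\vol\,P_{n^4}\le n^{A'}
\end{equation}
for some $A'=A'(d,A)$, using Ruzsa's covering argument \cite{R99}. By
\eqref{eq.bohr}, $cn^{-2d}\le\vol\,P_m\le Cn^A$ for $m\le n^{1/20}$. Among the
powers of $5$ there is therefore some $j$ with $5j\le n^{1/20}$ and
$\vol\,P_{5j}\le C_0\,\vol\,P_j$, where $C_0=C_0(d,A)$. Choose a maximal set
$E\subset P_{4j}$ for which the translates $x+P_j$, $x\in E$, are disjoint. It has
at most $C_0$ elements, and $P_{4j}\subset E+P_{2j}$. By induction, $P_{2jm}$ is
covered by the translates of $P_{2j}$ by sums of $m-1$ elements of $E$. There are
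at most $m^{C_0}$ such sums, which proves \eqref{eq.growth}.

Let $\varphi_t$ be the density of $\gamma_t$ on $\R^r$, and let $G$ be the
probability measure on $\Lambda$ proportional to $\varphi_{2t}$. By Poisson
summation, $\sum_{z\in\Lambda}\varphi_\tau(z-x)$ is largest at $x=0$, for every
$\tau>0$. This has two consequences. First, since
$\varphi_{2t}=\varphi_t*\varphi_t$ and $\varphi_t\le2^{r/2}\varphi_{2t}$, every
finite signed measure $\pi$ on $\Lambda$ satisfies
\begin{equation}\label{eq.discrete}
\|\pi*G\|\le2^{r/2}\,\|\pi*\gamma_t\| .
\end{equation}
Second, $\int e^{\alpha\cdot z}\,dG(z)\le e^{t|\alpha|^2}$ for all $\alpha$, whence
$G(|z|>N^4)\le1/n$. By Lemma~\ref{lem.lift}(ii), the measure $H=\Phi_*G$ gives mass
at least $1-1/n$ to $P$. Thus $|1-\widehat H|\le2n^{-1/20}$ on $\Theta$.

Let $\nu$ be the image under $\Phi$ of one of the factors \eqref{eq.factors}. For
a fixed integer $k$, consider the signed density
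$$
h=\nu*(\delta_0-H)^k*\gamma .
$$
If $|\theta|\le n$ and $\theta\notin\Theta$, then \eqref{eq.psi} and
Lemma~\ref{lem.lift}(i) give
$$
|\widehat{F_1}(\theta)|\le1-\tfrac14s^2+n^{-2}\le1-\tfrac15s^2 .
$$
For either factor, it follows that $|\widehat\nu(\theta)|\le e^{-cn^{1/10}}$.
Consider separately the regions $\Theta$, $\{|\theta|\le n\}\setminus\Theta$ and
$\{|\theta|>n\}$, using the decay of $\widehat\gamma$ on the last one. Plancherel's
identity shows that $\|h\|_{{\rm L}^2}\le C_k\,n^{-k/20}$.

On the other hand, $F_1$ and the law of $\Phi(X-Y)$ are carried by $P$. Up to a
mass $1/n$ each, the measures $\nu$, $H$ and $\gamma$ are therefore carried by
$P_{n^2}$, $P$ and $P_{n^3}$ respectively. So the integral of $|h|$ outside
$P_{n^4}$ is at most $C_k/n$. By \eqref{eq.growth} and the Cauchy--Schwarz
inequality,
$$
\int|h|\le C_k\,n^{A'/2-k/20}+C_k/n .
$$
Fix $k=\lceil10A'\rceil+20$. The right-hand side is then at most $C/n$.

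Finally, write $\delta_0=(\delta_0-H)^k+H*H'$, where $\|H'\|\le2^k$. We get
$$
\big\|\Phi_*(\nu_1-\nu_2)*\gamma\big\|\le C/n+2^k\,\big\|(\nu_1-\nu_2)*G\big\|,
$$
and \eqref{eq.discrete} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main2bis}]
Take $a$ and $\Pi$ from Proposition~\ref{prop.lattice}, and put
$D'=\delta_{\Phi a}*\CP(\Phi_*\Pi)$. By Lemma~\ref{lem.transfer},
\begin{align}
\big\|(F_1^n-D')*\gamma\big\|&\le C\,n^{-2/3}, \label{eq.first}\\
\big\|F_1^{\lfloor n/2\rfloor}*(\delta_0-F_1*\check F_1)*\gamma\big\|&\le C/n .
\label{eq.second}
\end{align}
It remains to restore the mass outside $\Omega$. Write $F=(1-p)F_\Omega+pF_2$,
where $F_2$ is a probability measure and $p\le n^{-2/3}$. Let
$b_j=\binom njp^j(1-p)^{n-j}$. Consider the measures
\begin{align*}
M_1&=\sum_jb_j\,F_1^{n-j}*F_2^j, \\
M_2&=F_1^n*\sum_jb_j\,(F_2*\check F_1)^j, \\
M_3&=F_1^n*\CP\big(np\,F_2*\check F_1\big).
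\end{align*}
By Lemma~\ref{lem.lift}(i), $F^n$ and $M_1$ can be coupled within distance
$n^{-2}$. Hence $\|(F^n-M_1)*\gamma\|\le Cn^{-2}$. Next,
$$
\big\|F_1^{n-j}*\big(\delta_0-(F_1*\check F_1)^j\big)*\gamma\big\|\le Cj/n .
$$
For $j\le n/2$ this follows from \eqref{eq.second} by telescoping, and for
$j>n/2$ it is trivial. Therefore $\|(M_1-M_2)*\gamma\|\le Cp$. The binomial law
with parameters $(n,p)$ and the Poisson law with mean $np$ differ by at most $2p$
in total variation norm \cite{BH84}, so $\|M_2-M_3\|\le2p$. Together with
\eqref{eq.first}, these bounds prove the theorem with
$D=D'*\CP(np\,F_2*\check F_1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.lattice}]
Dilate $F$ by the factor $n$, so that it is carried by $n\Z^d$. The hypothesis of
Theorem~\ref{thm.main2} holds, and we may take $\Omega\subset n\Z^d$. The vectors
$kx-\sum_jk_jv_j$ in the proof of Lemma~\ref{lem.lift} then lie in $n\Z^d$ and
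have norm less than $1$, so they vanish. Thus $\Phi\ell(x)=x$ and
$\Phi(\Lambda)\subset n\Z^d$. The law $D$ just constructed is consequently
carried by $n\Z^d$. Rounding to the nearest point of this lattice gives
$$
\|F^n-D\|\le\|(F^n-D)*\gamma\|+4\,\PP(|Z|\ge n/2)\le C\,n^{-2/3}. \qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{thm.main1}}\label{sec.6}

By Lemma~\ref{lem.density}, it suffices to approximate $F^n$ by a shifted compound
Poisson law when $F$ has a density. This problem is invariant under invertible
linear maps. We choose coordinates in which Theorem~\ref{thm.main2bis} applies
while all slabs of unit width have negligible mass.

Let $\beta=2^{d+1}+1$ and $\psi=\psi_{\R^d}$. Define
$$
\Theta_0=\{\theta:\psi(\theta)\le s/d\}, \qquad
\mathcal T=\Big\{\theta:\ \vol\{\lambda\in[0,1]:\lambda\theta\in\Theta_0\}\ge n^{-\beta}\Big\}.
$$
The set $\Theta_0$ contains a neighborhood of the origin. It is bounded, by the
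Riemann--Lebesgue lemma. The set $\mathcal T$ therefore has the same two
properties. Choose $\theta_1,\ldots,\theta_d\in\mathcal T$ whose determinant is,
in absolute value, at least half of the supremum over all such choices. After the
change of variables $x\mapsto(\theta_j\cdot x)_{1\le j\le d}$, these vectors become
the canonical basis $e_1,\ldots,e_d$. By Cramer's rule,
$\mathcal T\subset[-2,2]^d$ in the new coordinates.

Consider the points $\lambda\in[0,1]^d$ such that $\lambda_je_j\in\Theta_0$ for
every $j$. They form a set of volume at least $n^{-\beta d}$, on which $\psi\le s$
by subadditivity. Theorem~\ref{thm.main2bis} thus applies with $A=\beta d$. It
provides a shifted compound Poisson law $D$ with
\begin{equation}\label{eq.final}
\big\|(F^n-D)*\gamma\big\|\le C\,n^{-2/3},
\end{equation}
where $C$ depends only on $d$.

Now let $e$ be any unit vector. Since $3\sqrt d\,e\notin\mathcal T$, the set
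$\{\lambda\in[-1,1]:\lambda e\in\Theta_0\}$ has measure at most
$6\sqrt d\,n^{-\beta}$. Let $S$ have law $F^m$, where $m\ge\lfloor n/(d+1)\rfloor$.
By \eqref{eq.psi} and the one-dimensional case of \eqref{eq.esseen},
$$
\sup_a\PP\big(|e\cdot S-a|\le1\big)
\le C\int_{-1}^1|\widehat F(\lambda e)|^m\,d\lambda
\le C\big(n^{-\beta}+e^{-cn^{1/10}}\big)\le C\,n^{-\beta}.
$$
Split the $n$ summands into $d+1$ blocks of nearly equal size.
Lemma~\ref{lem.layer} applies with $h=2n$ and $\varepsilon=Cn^{1-\beta}$. It shows
that $F^n(\partial_{2n}K)\le C/n$ for every compact convex set $K$. Inserting this
and \eqref{eq.final} in \eqref{eq.smoothing}, with $h=n$, we conclude that
$$
\rho(F^n,D)\le C\,n^{-2/3}.
$$
This proves the upper bound in Theorem~\ref{thm.main1}. \qed

\end{document}
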